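\documentclass[a4paper,12pt]{article}
\usepackage{amssymb, amsmath}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Obs}[The]{Observation}
\newtheorem{Question}[The]{Question}
\newtheorem{Def}[The]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\proofend}{\hfill$\Box$\vspace{2ex}}
\begin{document}

\begin{center}
{\Large\bf Reducibility of the Moduli Space of\\[1ex] Calabi-Yau Structures on $\#_7(S^3\times S^3)$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
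\end{center}

\vspace{1ex}

\noindent{\small{\bf Abstract.} Reid's picture of the moduli of Calabi-Yau threefolds rests on the expectation that the complex structures with trivial canonical bundle on a connected sum of $r$ copies of $S^3\times S^3$ form one irreducible family. We show that this fails for $r=7$, even for Clemens manifolds satisfying the $\partial\bar\partial$-lemma. We construct two such manifolds, both conifold transitions of one Moishezon threefold, that are diffeomorphic but lie on different irreducible components. The components are distinguished by the {\bf holomorphic Chern-Simons invariant} of the tangent bundle. On one of them it is $2$-torsion, because of an involution that survives all small deformations. On the other, a monodromy computation modulo $5$ shows that it is not.}

\section{Introduction}\label{section:introduction}

Let $\Sigma_r=\#_r(S^3\times S^3)$ and let $\Nc_r$ be the set of isomorphism classes of compact complex threefolds that are diffeomorphic to $\Sigma_r$ and have trivial canonical bundle. Since $b_2(\Sigma_r)=0$, none of these threefolds is K\"ahler.

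The main source of examples is a construction of Clemens and Friedman ([Cle83], [Fri86]). Let $X$ be a simply connected Moishezon threefold with $K_X$ trivial. A {\it $(-1,-1)$-curve} in $X$ is a smooth rational curve with normal bundle $\Oc(-1)^{\oplus 2}$. Disjoint $(-1,-1)$-curves can be contracted to nodes, and the resulting space can be smoothed when their classes satisfy a linear relation with nonzero coefficients. The passage from $X$ to a smoothing $Y$ is a {\it conifold transition}. If the classes generate $H_2(X,\Z)$, then $Y$ belongs to some $\Nc_r$ and is called a {\bf Clemens manifold}.

Reid [Rei87] suggested that $\Nc_r$ might play for threefolds the role that the irreducible family of analytic K3 surfaces plays for the algebraic ones. The different families of algebraic Calabi-Yau threefolds would then appear, up to birational modification, on its boundary. This proposal is known as {\it Reid's fantasy} (see [Ros06] for a survey). Its central ingredient is an affirmative answer to the following

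\begin{Question}\label{Question:Reid} Is the moduli space $\Nc_r$ irreducible?
\end{Question}

Much is known about the individual members. The set $\Nc_r$ is non-empty for all $r\geq 2$ ([Fri91], [LT96]). Clemens manifolds coming from K\"ahler threefolds are balanced [FLY12]. Friedman [Fri19] proved the $\partial\bar\partial$-lemma for general Clemens manifolds, and Li [Li22] extended it to all small smoothings and proved that $H^3$ is polarised. By the Bogomolov-Tian-Todorov theorem in the form [Pop19, Theorem 1.2], a member of $\Nc_r$ that satisfies the $\partial\bar\partial$-lemma has a smooth Kuranishi space, whose dimension is $r-1$. None of these properties can tell two components apart and, to our knowledge, no two diffeomorphic Clemens manifolds were known to lie on different ones. We give such a pair.

\begin{The}\label{The:main} There exist a simply connected Moishezon threefold $X$ with trivial canonical bundle and two Clemens manifolds $Y_1$, $Y_2$, each obtained from $X$ by contracting two curves and smoothing, with the following properties.

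\vspace{1ex}

\noindent $(i)$\, $Y_1$ and $Y_2$ are diffeomorphic to $\Sigma_7$, satisfy the $\partial\bar\partial$-lemma and have smooth Kuranishi spaces of dimension $6$.

\noindent $(ii)$\, No holomorphic family of compact complex manifolds over an irreducible complex space has both $Y_1$ and $Y_2$ among its fibres.

\noindent $(iii)$\, $Y_1$ and $Y_2$ lie in different connected components of the space of complex structures on $\Sigma_7$ with smooth Kuranishi space.

\vspace{1ex}

\noindent In particular, $\Nc_7$ is {\bf reducible}.
\end{The}

In $(iii)$, complex structures are taken up to isomorphism, with the topology defined by the Kuranishi families. Let us stress what is not proved. We do not know whether the two components meet at obstructed complex structures. The theorem also leaves open the weaker forms of Reid's proposal in which $r$ is assumed large, or in which one passes to a limit over $r$. The value $r=7$ is forced by our method (cf. Observation \ref{Obs:seven}).

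\vspace{1ex}

The proof has two parts. In section \ref{section:CS} we attach to every $Y\in\Nc_r$ the class
$$\cs(Y)\in H^3(Y,\Oc_Y)/H^3(Y,\Z)$$
defined by the second Deligne-Chern class of $T_Y$. It is a version of the holomorphic Chern-Simons functional of [DT98]. If an automorphism of $Y$ changes the sign of the holomorphic volume form, then $2\cs(Y)=0$. In the non-K\"ahler setting there is no reason for an automorphism to extend from an open subset of a family to the whole family, but the identity $2\cs=0$ does extend, by analytic continuation. We then give a numerical condition on a conifold transition under which $2\cs\neq 0$ on its very general smoothing.

In sections \ref{section:K3} and \ref{section:X} we construct a threefold $X$ with an involution that changes the sign of the volume form and acts trivially on $H^1(X,T_X)$. It is a smoothing of two copies of $\Proj^3$, blown up along eight conics and glued along a quartic K3 surface by a symplectic involution. Contracting two ``lines'' exchanged by the involution gives $Y_1$. Contracting a ``line'' and a ``conic'' gives $Y_2$ (cf. section \ref{section:proof}).

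Several of the ideas have precedents. The use of an involution is modelled on the fact that the Ceresa normal function is torsion on the hyperelliptic locus, while its monodromy shows that it is not torsion in general (see [Hai95]). Pontryagin classes of mapping tori were used by Kreck [Kre79] to study diffeomorphisms of manifolds such as $\Sigma_r$. Gluing two threefolds by an automorphism of a K3 surface and then applying the smoothing theorem of Kawamata and Namikawa [KN94] is the method of Hashimoto and Sano [HS23].

\section{Preliminaries}\label{section:preliminaries}

\subsection{Involutions that survive all deformations}

Let $Z$ be a reduced compact complex space with hypersurface singularities and let $T_Z$ be its sheaf of derivations. It has a Kuranishi family ([Dou74], [Gra74]), whose base has Zariski tangent space $T^1(Z)=\mbox{Ext}^1(\Omega^1_Z,\Oc_Z)$. This family is complete at all nearby points [Bin80], and it is universal if $H^0(Z,T_Z)=0$ [Pal76]. Bases of Kuranishi families will be shrunk without further mention.

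\begin{Lem}\label{Lem:involution} Suppose that $H^0(Z,T_Z)=0$ and that an involution $\sigma$ of $Z$ acts trivially on $T^1(Z)$. Then $\sigma$ extends to an involution of the Kuranishi family that preserves every fibre. On every smooth fibre $Z_t$, the resulting involution acts trivially on $H^1(Z_t,T_{Z_t})$.
\end{Lem}

\noindent{\it Proof.} By universality, $\sigma$ extends to an automorphism of the family covering an automorphism $g$ of the base. The extension is unique because $H^0(Z,T_Z)=0$, so it is an involution. Thus $g$ has finite order and acts trivially on the Zariski tangent space, hence $g$ is the identity. The Kodaira-Spencer map at $t$ therefore takes invariant values, and it is surjective by completeness. \proofend

\subsection{Two smoothing theorems}

The first is [KN94, Theorem 4.2]. The fact that $X_0$ need not be projective is explained in [HS23, $\S$2] (see also [FFR21]).

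\begin{The}\label{The:KN} (Kawamata-Namikawa) Let $X_0=V\cup_S V'$ be a union of two smooth projective threefolds meeting transversally along a smooth surface $S$. Suppose that $\omega_{X_0}$ and $N_{S/V}\otimes N_{S/V'}$ are trivial and that $H^1(V,\Oc)=H^1(V',\Oc)=H^2(X_0,\Oc)=0$. Then $X_0$ is the central fibre of a proper flat family $\Xc\to\Delta$ over a disc such that $\Xc$ and all the other fibres are smooth.
\end{The}

The second is the case of two curves in the results of Friedman. Parts $(a)$ and $(b)$ are in [Fri86, $\S$4] and [Fri91, $\S$8], while $(c)$ is the main theorem of [Fri19].

\begin{The}\label{The:Friedman} (Friedman) Let $X$ be a Moishezon threefold with $K_X$ trivial, $h^{0,1}=h^{0,2}=0$ and $b_2=1$. Let $\Gamma_1,\Gamma_2\subset X$ be disjoint $(-1,-1)$-curves with nonzero classes in $H_2(X,\Q)$ and let $X\to\overline{X}$ contract them to nodes $x_1,x_2$.

\vspace{1ex}

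\noindent $(a)$\, We have $H^0(\overline{X},T_{\overline{X}})=H^0(X,T_X)=0$, and there is a natural exact sequence
\begin{equation}\label{eqn:Friedman}0\to H^1(X,T_X)\to T^1(\overline{X})\to T^1_{x_1}\oplus T^1_{x_2}\to H^2(X,T_X)\to 0,\end{equation}
where $T^1_{x_i}\simeq\C$ is the space of first order deformations of the node. The Kuranishi space $B$ of $\overline{X}$ is smooth, and the singular fibres are parametrised by a smooth hypersurface $B_0$. Over a disc through $0$ transversal to $B_0$, the total space is smooth.

\noindent $(b)$\, Every fibre $Y$ over $B\setminus B_0$ has trivial canonical bundle, and
$$\pi_1(Y)\simeq\pi_1(X),\qquad H_2(Y,\Z)\simeq H_2(X,\Z)/\langle\Gamma_1,\Gamma_2\rangle,\qquad \chi(Y)=\chi(X)-4.$$

\noindent $(c)$\, The fibres over a dense open subset of $B\setminus B_0$ satisfy the $\partial\bar\partial$-lemma.
\end{The}

Every closed $2$-connected $6$-manifold is diffeomorphic to some $\Sigma_r$ (see [Wal66]). So if $X$ is simply connected and $\Gamma_1,\Gamma_2$ generate $H_2(X,\Z)$, part $(b)$ gives
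\begin{equation}\label{eqn:r}Y\in\Nc_r\qquad\mbox{with}\qquad r=h^{2,1}(X)+2.\end{equation}

\section{The holomorphic Chern-Simons invariant}\label{section:CS}

\subsection{Definition and behaviour in families}

A holomorphic vector bundle $E$ on a complex manifold $Z$ has Chern classes in analytic Deligne cohomology. They commute with pullbacks and lift the integral Chern classes. (See [EV88, $\S$8]. The construction only uses the projective bundle formula, which holds on any complex manifold.) The Deligne complex $\Z(2)\to\Oc\to\Omega^1$ maps onto the complex $\Z(2)\to\Oc$, which is quasi-isomorphic to $\Oc^{\star}[-1]$. We thus get a functorial class
$$\widehat{c}_2(E)\in H^3(Z,\Oc^{\star})\qquad\mbox{such that}\qquad\beta(\widehat{c}_2(E))=c_2(E)\in H^4(Z,\Z),$$
where $\beta$ is the connecting map of the exponential sequence. Nothing else about $\widehat{c}_2$ will be used. All cohomology groups are written additively.

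\begin{Def} The {\bf holomorphic Chern-Simons invariant} of $Y\in\Nc_r$ is
$$\cs(Y):=\widehat{c}_2(T_Y)\in H^3(Y,\Oc^{\star})=H^3(Y,\Oc)/H^3(Y,\Z).$$
\end{Def}

The last identity, in which we divide by the image of $H^3(Y,\Z)$, holds because $H^4(Y,\Z)=0$. Let $\Omega$ be a holomorphic volume form on $Y$. Serre duality identifies $H^3(Y,\Oc)$ with $\C$ and the image of $\gamma\in H^3(Y,\Z)$ with the period $\int_Y\gamma\wedge\Omega$.

\begin{Lem}\label{Lem:2-torsion} If $Y\in\Nc_r$ has an automorphism $\sigma$ such that $\sigma^{\star}\Omega=-\Omega$, then $2\cs(Y)=0$.
\end{Lem}

\noindent{\it Proof.} By Serre duality, $\sigma$ acts as $-1$ on $H^3(Y,\Oc)$, hence on its quotient $H^3(Y,\Oc^{\star})$. It fixes $\cs(Y)$ because $\sigma^{\star}T_Y\simeq T_Y$. \proofend

Let $\pi:\Yc\to T$ be a holomorphic family of members of $\Nc_r$ over a connected complex manifold. The sheaf $R^3\pi_{\star}\Oc$ is a line bundle with fibres $H^3(Y_t,\Oc)$. If $U\subset T$ is a contractible Stein open subset and $\Yc_U=\pi^{-1}(U)$, then $H^k(\Yc_U,\Z)=H^k(Y_t,\Z)$ for all $t\in U$. The exponential sequence gives the exact sequence
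\begin{equation}\label{eqn:exp}H^2(\Yc_U,\Oc^{\star})\stackrel{\beta}{\longrightarrow}H^3(\Yc_U,\Z)\stackrel{\per}{\longrightarrow}H^0(U,R^3\pi_{\star}\Oc)\longrightarrow H^3(\Yc_U,\Oc^{\star})\longrightarrow 0.\end{equation}

\begin{Lem}\label{Lem:dichotomy} Let $T_0=\{t\in T\,;\,2\cs(Y_t)=0\}$. Either $T_0$ is meagre in $T$, or $T_0=T$ and $2\widehat{c}_2(T_{\Yc/T})$ vanishes on $\Yc_U$ for every contractible Stein open subset $U\subset T$.
\end{Lem}

\noindent{\it Proof.} For such a $U$, lift $2\widehat{c}_2(T_{\Yc/T})$ to a section $w\in H^0(U,R^3\pi_{\star}\Oc)$. By functoriality,
$$T_0\cap U=\bigcup_{\gamma\in H^3(\Yc_U,\Z)}\{t\in U\,;\,w(t)=\per(\gamma)(t)\}.$$
This is a countable union of analytic subsets of $U$. If they are all proper, $T_0\cap U$ is meagre. Otherwise $w=\per(\gamma)$ for some $\gamma$, so $2\widehat{c}_2(T_{\Yc/T})$ vanishes on $\Yc_U$ and $U\subset T_0$. By Baire's theorem, two sets $U$ that meet fall under the same alternative. The statement follows since $T$ is connected. \proofend

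\subsection{Monodromy around a conifold degeneration}

\begin{Prop}\label{Prop:divisibility} In the setting of Theorem \ref{The:Friedman}, suppose that $X$ is simply connected and that $H_2(X,\Z)\simeq\Z$. Let $H$ generate $H^2(X,\Z)$ and suppose that $d_1=H\cdot\Gamma_1$ and $d_2=H\cdot\Gamma_2$ are coprime. If
$$d_1^2+d_2^2\quad\mbox{does not divide}\quad 2\,(c_2(X)\cdot H+d_1+d_2),$$
then $2\cs(Y_t)\neq 0$ for all $t$ outside a meagre subset of $B\setminus B_0$.
\end{Prop}

\noindent{\it Proof.} Write $B=B_0\times\Delta$, with $B_0$ a polydisc. Let $\Yc\to T=B_0\times\Delta^{\star}$ be the family of smooth fibres. By (\ref{eqn:r}), these belong to some $\Nc_r$. We suppose that the second alternative of Lemma \ref{Lem:dichotomy} holds and deduce the divisibility.

\vspace{1ex}

\noindent{\it Step 1: the map $\per$ is injective for every contractible Stein open subset $U\subset T$.}

Let $\per(\gamma)=0$. Pick $t_0\in U$ such that $Y_{t_0}$ satisfies the $\partial\bar\partial$-lemma, and a holomorphic family of volume forms $\Omega_t$ near $t_0$. Then $\int\gamma\wedge\Omega_t=0$ for all $t$ near $t_0$. The derivative of the De Rham class of $\Omega_t$ at $t_0$, in a direction with Kodaira-Spencer class $\theta$, is $\theta\lrcorner\,\Omega_{t_0}$ modulo $\C\,\Omega_{t_0}$ (see the proof of the local Torelli theorem in [Pop19, $\S$5.1]). The family is complete at $t_0$, so $\Omega_{t_0}$ and these derivatives span $F^2=H^{3,0}\oplus H^{2,1}$. Thus $\gamma$ is orthogonal to the Lagrangian subspace $F^2$, hence lies in it. Being real, it lies in $F^2\cap\overline{F^2}=0$. As $H^3(\Sigma_r,\Z)$ has no torsion, $\gamma=0$.

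\vspace{1ex}

\noindent{\it Step 2: $2c_2(T_{\Yc/T})=0$ in $H^4(\Yc,\Z)$.}

Cover $T$ by the open subsets $U_{\pm}=B_0\times(\Delta\setminus\pm\R_{\geq 0})$. These, as well as the two components of $U_+\cap U_-$, are contractible and Stein. The class $2\widehat{c}_2(T_{\Yc/T})$ vanishes over $U_+$ and over $U_-$. It is therefore the Mayer-Vietoris coboundary $\delta\alpha$ of a class $\alpha\in H^2(\Yc_{U_+\cap U_-},\Oc^{\star})$. By (\ref{eqn:exp}) and Step 1, $\beta\alpha=0$. Hence
$$2c_2(T_{\Yc/T})=\beta\delta\alpha=\pm\,\delta\beta\alpha=0.$$

\noindent{\it Step 3: two intersection numbers.}

Let $W$ be the total space over a small closed disc in $\{0\}\times\Delta$ centred at $0$. It is a smooth complex fourfold with boundary, and it retracts onto $\overline{X}$. Thus $H_4(W,\Z)=H_4(X,\Z)$ is generated by the class $A$ dual to $H$. By Step 2, $2c_2(W)$ vanishes on $\partial W$, so it comes from $H^4(W,\partial W,\Z)\simeq H_4(W,\Z)=\Z A$. It follows that
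\begin{equation}\label{eqn:divides}A\cdot A\quad\mbox{divides}\quad 2\,c_2(W)\cdot A.\end{equation}

Let $b:\widetilde{W}\to W$ blow up $x_1$ and $x_2$, with exceptional divisors $P_i\simeq\Proj^3$. The strict transform $j:\widetilde{X}\hookrightarrow\widetilde{W}$ of $\overline{X}$ is the blow-up of $X$ along $\Gamma_1$ and $\Gamma_2$. It meets $P_i$ transversally along its exceptional quadric $Q_i$. With $Q=Q_1+Q_2$, we have $c_1(\widetilde{X})=-Q$, and the normal bundle of $\widetilde{X}$ has class $-2Q$.

Put $\widetilde{A}=j_{\star}H$, so that $b_{\star}\widetilde{A}=A$, and let $\Pi_i$ be a plane in $P_i$. The restriction of $\widetilde{A}$ to $P_i$ is $d_i$ times the class of a line, while that of $\Pi_i$ is minus the class of a line. Since $b^{\star}A$ restricts to zero on $P_i$, we get $b^{\star}A=\widetilde{A}+d_1\Pi_1+d_2\Pi_2$. Moreover, $\widetilde{A}\cdot\widetilde{A}=-2\,H^2\cdot Q=0$. Hence
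\begin{equation}\label{eqn:AA}A\cdot A=b^{\star}A\cdot\widetilde{A}=d_1^2+d_2^2.\end{equation}

The formula for blowing up points of a fourfold reads $c_2(\widetilde{W})=b^{\star}c_2(W)+2P_1^2+2P_2^2$. On the other hand, the normal bundle sequence gives $j^{\star}c_2(\widetilde{W})=c_2(\widetilde{X})+2Q^2$. So $j^{\star}b^{\star}c_2(W)=c_2(\widetilde{X})$. Since $c_1(X)=0$, the formula for blowing up curves in a threefold says that $c_2(\widetilde{X})$ is the pullback of $c_2(X)+\Gamma_1+\Gamma_2$. Hence
\begin{equation}\label{eqn:c2A}c_2(W)\cdot A=c_2(\widetilde{X})\cdot H=c_2(X)\cdot H+d_1+d_2.\end{equation}
The divisibility follows from (\ref{eqn:divides}), (\ref{eqn:AA}) and (\ref{eqn:c2A}). \proofend

\section{A quartic surface with sixteen conics}\label{section:K3}

We refer to [Huy16] for the Torelli theorem and the other standard facts on K3 surfaces. An involution is {\it symplectic} if it preserves the holomorphic $2$-form. It then has eight fixed points, at which its differential is $-\mbox{Id}$.

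\begin{Prop}\label{Prop:K3} There exist a smooth quartic surface $S\subset\Proj^3$ with hyperplane class $H$, a symplectic involution $\iota$ of $S$ with $\iota^{\star}H=H$, and smooth conics $C_1,\dots,C_8\subset S$ such that, if we put $C_i'=\iota(C_i)$:

\vspace{1ex}

\noindent $(a)$\, the lattice $M=\mbox{Pic}(S)$ is generated by $H$, the $C_i$ and the $C_i'$, subject to the single relation
\begin{equation}\label{eqn:relation}\sum_{i=1}^8(C_i+C_i')=8H;\end{equation}

\noindent $(b)$\, $\iota$ acts trivially on the orthogonal complement of $M$ in $H^2(S,\Z)$;

\noindent $(c)$\, $S$ contains no lines, $C_1\cdot C_2=C_1\cdot C_3=1$ and $(C_1+\dots+C_7)\cdot C_8=9$.
\end{Prop}

We first build $M$ as an abstract lattice, out of two positive definite ones.

Let $u_1,\dots,u_4,v_1,\dots,v_4$ be an orthonormal basis of $\R^8$ and put
$$e_k=u_k+v_k\ \ (1\leq k\leq 4),\quad e_5=u_1+u_2,\quad e_6=u_2+u_3,\quad e_7=u_3+u_4,\quad e_8=u_4-u_1.$$
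These vectors form a basis of the root lattice $D_8$ of integer vectors with even coordinate sum. The vector $\varepsilon=\frac12\sum e_i=\frac12(1,3,3,3,1,1,1,1)$ has square $8$, so $E=D_8+\Z\varepsilon$ is the even unimodular lattice $E_8$. For $i\neq j$, the product $\langle e_i,e_j\rangle$ is nonzero exactly when $\{i,j\}$ is an edge of one of the triangles
$$\{1,5,8\},\qquad\{2,5,6\},\qquad\{3,6,7\},\qquad\{4,7,8\}.$$
It equals $-1$ on the edges $\{1,8\}$ and $\{5,8\}$, and $1$ on the other ten.

Define symmetric weights by $w_{ij}=1$ on these twelve edges, $w_{14}=w_{23}=2$, and $w_{ij}=0$ otherwise. The total weight at each vertex is $4$. Let $P$ be the group with generators $p_1,\dots,p_8$ and relation $\sum p_i=0$, equipped with the quadratic form
$$\Big|\sum_i s_ip_i\Big|^2=\sum_{i<j}w_{ij}\,(s_i-s_j)^2.$$
Thus $|p_i|^2=4$ and $\langle p_i,p_j\rangle=-w_{ij}$ for $i\neq j$.

\begin{Lem}\label{Lem:cut} Every nonzero $p\in P$ satisfies $|p|^2\geq 4$.
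\end{Lem}

\noindent{\it Proof.} If $p=\sum s_ip_i\neq 0$, the $s_i$ are not all equal. Then $|p|^2$ is at least the total weight of the edges joining $I=\{i\,;\,s_i=\max_j s_j\}$ to its complement. Suppose that this partition separates the cycle $5,6,7,8$. It then cuts at least two edges of the cycle, hence two of the triangles, and each of these contributes $2$. Otherwise, one of the two parts is contained in $\{1,2,3,4\}$. If that part is a single vertex, the weight is $4$. If it has at least two vertices, each contributes $2$ through its triangle. \proofend

On the vector space $\Q H\oplus P_{\Q}\oplus E_{\Q}$, consider the form for which the three summands are orthogonal, $H^2=4$, and $x\cdot y=-2\langle x,y\rangle$ on the last two summands. Its signature is $(1,15)$. Put
$$C_i=\tfrac12(H+p_i+e_i),\qquad C_i'=\tfrac12(H+p_i-e_i),$$
and let $M$ be the group generated by $H$, the $C_i$ and the $C_i'$. It has rank $16$, so the relations among its $17$ generators are the multiples of (\ref{eqn:relation}). We have $H\cdot C_i=2$, $C_i^2=-2$, $C_i\cdot C_i'=0$ and, for $i\neq j$,
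\begin{equation}\label{eqn:CiCj}C_i\cdot C_j=1+\tfrac12\big(w_{ij}-\langle e_i,e_j\rangle\big),\qquad C_i\cdot C_j'=1+\tfrac12\big(w_{ij}+\langle e_i,e_j\rangle\big).\end{equation}
The same formulae hold with $C$ and $C'$ exchanged. Hence $M$ is an even lattice. It contains $E$, since $e_i=C_i-C_i'$ and $\varepsilon=\sum C_i-4H$. By (\ref{eqn:CiCj}), $C_i\cdot C_j=1$ for $i\neq j$, except that
\begin{equation}\label{eqn:twos}C_1\cdot C_4=C_2\cdot C_3=C_1\cdot C_8=C_5\cdot C_8=2.\end{equation}

\begin{Lem}\label{Lem:short} The number $x\cdot H$ is even for all $x\in M$. There is no $x\in M$ for which $(x\cdot H,\,x^2)$ equals $(0,-2)$ or $(2,0)$.
\end{Lem}

\noindent{\it Proof.} Every $x\in M$ can be written as $\frac12(mH+p+e)$, with $m\in\Z$, $p=\sum s_ip_i$, $e=\sum t_ie_i$ and integers $s_i\equiv t_i\pmod 2$. Then
$$x\cdot H=2m,\qquad x^2=m^2-\tfrac12\big(|p|^2+|e|^2\big).$$
The two cases to be excluded correspond to $|p|^2+|e|^2=4$ and $|p|^2+|e|^2=2$. If $p$ and $e$ are both nonzero, this sum is at least $4+2$ by Lemma \ref{Lem:cut}. If $p=0$, the $t_i$ all have the same parity, so $e\in 2E$ and $|e|^2$ is $0$ or at least $8$. If $e=0$, the $s_i$ are even, so $|p|^2$ is $0$ or at least $16$. \proofend

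\begin{Lem}\label{Lem:embedding} The lattice $M$ embeds primitively in the K3 lattice $\Lambda$.
\end{Lem}

\noindent{\it Proof.} By [Nik80, Corollary 1.12.3], an even lattice of signature $(1,15)$ embeds primitively in $\Lambda$ if its discriminant group can be generated by fewer than $22-16=6$ elements. So it suffices to show that the form on $M/qM$ has rank at least $12$ for every prime $q$.

Let $q=2$. The products $e_i\cdot e_j$ are even. The matrix $(C_i\cdot e_j)=-(\langle e_i,e_j\rangle)$ has rank $6$ modulo $2$, because the discriminant group of $D_8$ is $(\Z/2)^2$. Choose six $C_i$ and six $e_j$ giving an invertible minor. The Gram matrix of these twelve vectors is invertible modulo $2$.

Let $q$ be odd. After inverting $2$, the lattice $M$ becomes the orthogonal sum of $\Z H$, $P$ and $E$. The first and last summands contribute $1+8$ to the rank. The minor of $(\langle p_i,p_j\rangle)$ with rows $1,2,3$ and columns $5,6,7$ is triangular with diagonal entries $-1$. So $P$ contributes at least $3$. \proofend

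\noindent{\it Proof of Proposition \ref{Prop:K3}.} By Lemma \ref{Lem:embedding} and the surjectivity of the period map, there is a marked K3 surface $S$ with $\mbox{Pic}(S)=M$. After changing the marking by a sign and by reflections in $(-2)$-classes, we may assume that $H$ is nef. By Lemma \ref{Lem:short}, no $(-2)$-class is orthogonal to $H$, so $H$ is ample. By the same lemma, no isotropic class has degree $1$ or $2$. Saint-Donat's theorem [SD74] then shows that $H$ embeds $S$ as a quartic. All degrees are even, so $S$ contains no lines. The $(-2)$-classes $C_i$ and $C_i'$ have degree $2$ and are effective by Riemann-Roch, so they are represented by smooth conics. Together with (\ref{eqn:twos}), this proves $(c)$.

As a sublattice of $\Lambda$, $E$ is isomorphic to $E_8(-2)$, so its dual is $\frac12E$. If $x_E$ denotes the orthogonal projection of $x\in\Lambda$ onto $E_{\Q}$, then $x\mapsto x-2x_E$ is therefore an isometry of $\Lambda$. It is the identity on $M^{\perp}$, fixes the ample class $H$ and exchanges $C_i$ with $C_i'$. By the Torelli theorem, it is induced by a symplectic involution $\iota$. This proves $(a)$ and $(b)$. \proofend

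\section{A Moishezon threefold with a persistent involution}\label{section:X}

\subsection{The building block}

Blow up $\Proj^3$ along $C_1$, then along the strict transform of $C_2$, and so on up to $C_8$. Let $V_1,\dots,V_8=V$ be the resulting smooth projective threefolds. At each stage, the strict transform of $S$ is an anticanonical divisor isomorphic to $S$, and we still denote it by $S$. Its normal bundle in $V_k$ has class $4H-C_1-\dots-C_k$. In $V$, this class is
$$D=4H-\sum_{i=1}^8C_i,\qquad\mbox{and}\qquad D+\iota^{\star}D=0$$
by (\ref{eqn:relation}). We have $b_3(V)=0$ and $\chi(V)=20$. Restriction to $S$ identifies $H^2(V,\Z)$ with the lattice $N\subset M$ with basis $H,C_1,\dots,C_8$.

\begin{Lem}\label{Lem:curves} The open subset $V\setminus S$ contains $(-1,-1)$-curves $\ell$ and $\Gamma$ with $H\cdot\ell=1$ and $H\cdot\Gamma=2$.
\end{Lem}

\noindent{\it Proof.} The plane $\Pi$ of $C_1$ cuts $S$ along $C_1+R$, where $R$ is a smooth conic. By Proposition \ref{Prop:K3}, $R\cdot C_2=R\cdot C_3=1$. Let $\Pi_k$ be the strict transform of $\Pi$ in $V_k$. Then $\Pi_1\simeq\Proj^2$ has normal bundle $\Oc(1-2)=\Oc(-1)$ and meets $S$ along $R$. Thus $C_2$ meets $\Pi_1$ transversally at a single point $q_2\in R$. The surface $\Pi_2$ is the blow-up of $\Pi_1$ at $q_2$, its normal bundle is the pullback of $\Oc(-1)$, and it meets $S$ along the strict transform of $R$. In the same way, $\Pi_3$ is the blow-up of $\Pi_2$ at a point $q_3$ of this strict transform.

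Let $\ell\subset\Pi_3$ be the strict transform of the line through $q_2$ and $q_3$ (the tangent to $R$ if $q_3$ lies over $q_2$). It has self-intersection $-1$ in $\Pi_3$, and the normal bundle of $\Pi_3$ has degree $-1$ on it. So $\ell$ is a $(-1,-1)$-curve in $V_3$. Its intersection number with the strict transform of $R$ is $2-1-1=0$. Hence $\ell$ is disjoint from $S$ and is not affected by the remaining blow-ups.

The normal bundle of $S$ in $V_7$ has degree $8-9=-1$ on $C_8$. So we have an exact sequence
$$0\to N_{C_8/S}=\Oc(-2)\to N_{C_8/V_7}\to\Oc(-1)\to 0,$$
which splits because $H^1(\Proj^1,\Oc(-1))=0$. The last exceptional divisor $G$ is the bundle of lines in $N_{C_8/V_7}$, and $S$ meets it along the section defined by $\Oc(-2)$. Let $\Gamma$ be the section defined by a complementary summand $\Oc(-1)$. It is disjoint from $S$ and has degree $2$. Its normal bundle in $G$ is $\mbox{Hom}(\Oc(-1),\Oc(-2))=\Oc(-1)$, and $N_{G/V}$ restricts to $\Oc(-1)$ on it. So $\Gamma$ is a $(-1,-1)$-curve. \proofend

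\subsection{Gluing and smoothing}

Let $V'$ be a second copy of $V$. Let $X_0=V\cup_SV'$ be the normal crossing variety obtained by identifying $x\in S\subset V$ with $\iota(x)\in S\subset V'$. We identify the double surface with $S\subset V$. Then $H^2(V',\Z)$ restricts to $N'=\iota^{\star}N$, and $N+N'=M$. Since $\iota^2=\mbox{Id}$, exchanging the two copies of $V$ defines an involution $\sigma$ of $X_0$, which induces $\iota$ on $S$.

Let $\Omega_V$ be a meromorphic $3$-form on $V$ with divisor $-S$. Since $\iota$ preserves its residue, the pair $(\Omega_V,-\Omega_V)$ defines a nowhere vanishing section $\Omega_0$ of $\omega_{X_0}$, and
\begin{equation}\label{eqn:sign}\sigma^{\star}\Omega_0=-\Omega_0.\end{equation}
The bundle $N_{S/V}\otimes N_{S/V'}$ has class $D+\iota^{\star}D=0$. The exact sequence
\begin{equation}\label{eqn:MV}0\to\Oc_{X_0}\to\Oc_V\oplus\Oc_{V'}\to\Oc_S\to 0\end{equation}
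gives $H^1(X_0,\Oc)=H^2(X_0,\Oc)=0$. So Theorem \ref{The:KN} provides a smoothing $\Xc\to\Delta$ of $X_0$.

\begin{Lem}\label{Lem:T1} We have $H^0(X_0,T_{X_0})=0$, and $\sigma$ acts trivially on $T^1(X_0)$.
\end{Lem}

\noindent{\it Proof.} A derivation of $\Oc_{X_0}$ is a pair of vector fields on $V$ and $V'$ that are tangent to $S$ and agree on $S$. Hence the exact sequence
$$0\to T_V(-S)\oplus T_{V'}(-S)\to T_{X_0}\to T_S\to 0.$$
Contraction with $\Omega_V$ identifies the sequence $0\to T_V(-S)\to T_V(-\log S)\to T_S\to 0$ with the residue sequence
$$0\to\Omega^2_V\to\Omega^2_V(\log S)\to\Omega^1_S\to 0.$$
The connecting map $H^1(S,\Omega^1_S)\to H^2(V,\Omega^2_V)$ of the latter is dual to the restriction map $H^{1,1}(V)\to H^{1,1}(S)$. The same holds for $V'$. Since $h^{2,0}(V)=h^{2,1}(V)=0$ and $H^0(S,T_S)=0$, we get
$$H^0(X_0,T_{X_0})=0\qquad\mbox{and}\qquad H^1(X_0,T_{X_0})\simeq H^{1,1}(S)\cap M^{\perp}.$$
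This isomorphism is equivariant because $\iota$ is symplectic. By Proposition \ref{Prop:K3}$(b)$, $\sigma$ acts trivially on $H^1(X_0,T_{X_0})$.

The quotient $T^1(X_0)/H^1(X_0,T_{X_0})$ embeds in the space of sections of the sheaf $\mathcal{E}xt^1(\Omega^1_{X_0},\Oc)\simeq N_{S/V}\otimes N_{S/V'}\simeq\Oc_S$. The action of $\sigma$ on this one-dimensional space can be read off at a fixed point of $\iota$. Near such a point, $X_0$ is the hypersurface $\{yy'=0\}$ and $\sigma(y,y',z_1,z_2)=(y',y,-z_1,-z_2)$. The local generator is the deformation $yy'=t$, which is invariant. So $\sigma$ acts trivially on the quotient as well. Having finite order, it acts trivially on $T^1(X_0)$. \proofend

\begin{Prop}\label{Prop:X} For small $t\neq 0$, the fibre $X=X_t$ of $\Xc\to\Delta$ has the following properties.

\vspace{1ex}

\noindent $(a)$\, $X$ is a Moishezon threefold with trivial canonical bundle and $h^{0,1}=h^{0,2}=0$. It carries a line bundle $H$ with $H^3=2$ and $c_2(X)\cdot H=44$.

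\noindent $(b)$\, $X$ is simply connected, the degree with respect to $H$ is an isomorphism $H_2(X,\Z)\simeq\Z$, and $h^{2,1}(X)=5$.

\noindent $(c)$\, $X$ has an involution $\sigma$ that fixes the class of $H$, acts as $-1$ on $H^0(X,K_X)$ and acts trivially on $H^1(X,T_X)$.

\noindent $(d)$\, $X$ contains $(-1,-1)$-curves $\ell$ and $\Gamma'$, of degrees $1$ and $2$, such that $\ell$ is disjoint from $\sigma(\ell)$ and from $\Gamma'$.
\end{Prop}

\noindent{\it Proof.} $(a)$\, The vanishing of $H^1(\Oc)$ and $H^2(\Oc)$ passes from $X_0$ to the nearby fibres and, after shrinking $\Delta$, to $\Xc$. Hence $\mbox{Pic}(\Xc)=H^2(\Xc,\Z)=H^2(X_0,\Z)=\mbox{Pic}(X_0)$. In particular, $K_X$ is trivial.

Since $\iota^{\star}H=H$, the hyperplane bundles of $V$ and $V'$ glue to a $\sigma$-invariant line bundle $H$ on $X_0$, which extends to $\Xc$. Twisting (\ref{eqn:MV}) by $H$, we see that $H$ is globally generated on $X_0$, with $h^0=4$ and no higher cohomology. The same then holds on $X$. We have $H^3=1+1=2$, so the resulting map $X\to\Proj^3$ is surjective and $X$ is Moishezon. The Riemann-Roch formula $4=\frac16H^3+\frac1{12}\,c_2(X)\cdot H$ gives $c_2(X)\cdot H=44$.

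\vspace{1ex}

$(b)$\, Since $\Xc$ is smooth, $X$ is obtained by gluing the complements $V^{\circ}$, $V'^{\circ}$ of open tubular neighbourhoods of $S$ in $V$, $V'$ along their common boundary $L$. This boundary is the circle bundle over $S$ with Euler class $D$. As $V$ is simply connected, $\pi_1(V^{\circ})$ is normally generated by a small loop around $S$. A fibre of the last exceptional divisor is a sphere that meets $S$ transversally once, so this loop is trivial. By van Kampen's theorem, $X$ is simply connected.

The group $\overline{N}=N/\Z D$ is free with basis $H,C_1,\dots,C_7$, and similarly for $\overline{N}'=N'/\Z D$. By Proposition \ref{Prop:K3}$(a)$, the difference map gives an exact sequence
$$0\to\Z\,(H,H)\to\overline{N}\oplus\overline{N}'\to M/\Z D\to 0.$$
In particular, $M/\Z D$ is free. Since $M$ is primitive in $\Lambda=H^2(S,\Z)$, the class $D$ is primitive in $\Lambda$, and the map
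$$\varphi:\overline{N}\oplus\overline{N}'\to\Lambda/\Z D$$
has kernel $\Z\,(H,H)$ and free cokernel.

The Gysin sequences of $L$ and of the pair $(V,V^{\circ})$ give $H_1(L,\Z)=0$, $H_2(L,\Z)=\mbox{Hom}(\Lambda/\Z D,\Z)$ and $H_2(V^{\circ},\Z)=\mbox{Hom}(\overline{N},\Z)$. By Mayer-Vietoris, $H_2(X,\Z)$ is the cokernel of the transpose of $\varphi$. As the cokernel of $\varphi$ is free, this is $\mbox{Hom}(\ker\varphi,\Z)$. So the degree with respect to $H$ identifies $H_2(X,\Z)$ with $\Z$. Finally, $\chi(X)=2\,(20-24)=-8$, so $b_3(X)=12$. Moishezon manifolds have a Hodge decomposition [DGMS75], hence $h^{2,1}(X)=5$.

\vspace{1ex}

$(c)$\, The family $\Xc$ is a pullback of the Kuranishi family of $X_0$. By Lemmas \ref{Lem:involution} and \ref{Lem:T1}, $\sigma$ extends fibrewise to $\Xc$ and acts trivially on $H^1(X,T_X)$. The other two assertions hold on $X_0$ (cf. (\ref{eqn:sign})), hence on $X$ by continuity.

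\vspace{1ex}

$(d)$\, Take the curves $\ell\subset V\setminus S$ and $\Gamma'=\sigma(\Gamma)\subset V'\setminus S$ given by Lemma \ref{Lem:curves}. In $X_0$, the curve $\ell$ is disjoint from $\sigma(\ell)$ and $\Gamma'$, which lie in the other component. These curves lie in the smooth locus of $X_0$ and their normal bundles have no cohomology. So they deform uniquely to $(-1,-1)$-curves in $X$, and disjointness is preserved. \proofend

\section{The two components}\label{section:proof}

\noindent{\it Proof of Theorem \ref{The:main}.} Let $X$ be as in Proposition \ref{Prop:X}. Let $\overline{X}_1$ be the contraction of $\ell$ and $\sigma(\ell)$, and let $\overline{X}_2$ be the contraction of $\ell$ and $\Gamma'$. Theorem \ref{The:Friedman} applies to both. Since $\ell$ generates $H_2(X,\Z)$, all their small smoothings belong to $\Nc_7$ by (\ref{eqn:r}).

\vspace{1ex}

\noindent{\it The manifold $Y_1$.} The involution $\sigma$ descends to $\overline{X}_1$ and acts on the sequence (\ref{eqn:Friedman}). It exchanges the two nodes, so its eigenvalues on $T^1_{x_1}\oplus T^1_{x_2}$ are $1$ and $-1$. The space
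$$H^2(X,T_X)\simeq H^{2,2}(X)\otimes H^0(X,K_X)^{\star}$$
is one-dimensional, and $\sigma$ acts on it as $-1$ by Proposition \ref{Prop:X}$(c)$. So $\sigma$ acts trivially on the kernel of the surjection $T^1_{x_1}\oplus T^1_{x_2}\to H^2(X,T_X)$. It also acts trivially on $H^1(X,T_X)$, hence on $T^1(\overline{X}_1)$.

By Lemma \ref{Lem:involution}, $\sigma$ extends to every fibre of the Kuranishi family of $\overline{X}_1$, where it still changes the sign of the holomorphic volume form. Let $Y_1$ be a smooth fibre that satisfies the $\partial\bar\partial$-lemma. The family is complete at $Y_1$, so Lemma \ref{Lem:2-torsion} shows that $Y=Y_1$ has the following property:

\vspace{1ex}

\noindent$(\star)$\quad{\it every sufficiently small deformation of $Y$ belongs to $\Nc_7$ and satisfies $2\cs=0$.}

\vspace{2ex}

\noindent{\it The manifold $Y_2$.} For $\overline{X}_2$ we have $(d_1,d_2)=(1,2)$, so
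$$d_1^2+d_2^2=5\qquad\mbox{and}\qquad 2\,(c_2(X)\cdot H+d_1+d_2)=94.$$
By Proposition \ref{Prop:divisibility} and Theorem \ref{The:Friedman}$(c)$, there is a smoothing $Y_2$ of $\overline{X}_2$ that satisfies the $\partial\bar\partial$-lemma and has $2\cs(Y_2)\neq 0$.

\vspace{2ex}

\noindent{\it Conclusion.} The Kuranishi spaces of $Y_1$ and $Y_2$ are smooth by [Pop19, Theorem 1.2]. Their dimension is $h^{2,1}=6$. This proves $(i)$.

Now consider a family of compact complex manifolds $(Y_t)_{t\in T}$ over a connected complex manifold, one fibre of which has property $(\star)$. We claim that all its fibres belong to $\Nc_7$ and satisfy $2\cs=0$. They are all diffeomorphic to $\Sigma_7$. The set of $t$ for which both $K_{Y_t}$ and $K_{Y_t}^{-1}$ have nonzero sections is analytic and has non-empty interior. So it is the whole of $T$, and all the fibres belong to $\Nc_7$. The set $T_0$ of Lemma \ref{Lem:dichotomy} has non-empty interior too, so $T_0=T$. This proves the claim.

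A family over an irreducible complex space can be pulled back to a resolution of the reduced base, which is a connected manifold. By the claim, if $Y_1$ is a fibre of such a family, then $Y_2$ is not. This proves $(ii)$.

Property $(\star)$ is open, by the completeness of Kuranishi families at nearby points. Suppose that $Y$ has a smooth Kuranishi space and is a limit of manifolds with property $(\star)$. The claim, applied to the Kuranishi family of $Y$, shows that $Y$ has property $(\star)$. So $(\star)$ defines an open and closed subset of the space in $(iii)$, which contains $Y_1$ but not $Y_2$. \proofend

We end by explaining why the same mechanism cannot work for other values of $r$.

\begin{Obs}\label{Obs:seven} Let $Y\in\Nc_r$ satisfy the $\partial\bar\partial$-lemma. Suppose that an involution $\sigma$ of $Y$ satisfies $\sigma^{\star}\Omega=-\Omega$ and acts trivially on $H^1(Y,T_Y)$. Then $\sigma$ has exactly $16$ fixed points and $r=7$.
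\end{Obs}

\noindent{\it Proof.} At a fixed point, $d\sigma$ has determinant $-1$, so every component of the fixed locus is a point or a surface. The current of integration on a surface would be exact since $b_2(Y)=0$, hence equal to $i\partial\bar\partial\psi$ for a plurisubharmonic function $\psi$. This is impossible on a compact manifold. So there are finitely many fixed points, say $k$. The holomorphic Lefschetz formula gives $k/8=1+1$, so $k=16$. The involution acts as $-1$ on $H^{3,0}$ and on $H^{2,1}\simeq H^1(Y,T_Y)\otimes H^{3,0}$, hence on the whole of $H^3(Y,\C)$. The topological Lefschetz formula gives $16=2+2r$. \proofend

\noindent{\bf References.}

{\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{1ex}

[Bin80]\, J. Bingener --- {\it Offenheit der Versalit\"at in der analytischen Geometrie} --- Math. Z. {\bf 173} (1980), 241-281.

[Cle83]\, C. H. Clemens --- {\it Double Solids} --- Adv. Math. {\bf 47} (1983), 107-230.

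[DGMS75]\, P. Deligne, Ph. Griffiths, J. Morgan, D. Sullivan --- {\it Real Homotopy Theory of K\"ahler Manifolds} --- Invent. Math. {\bf 29} (1975), 245-274.

[DT98]\, S. K. Donaldson, R. P. Thomas --- {\it Gauge Theory in Higher Dimensions} --- in The Geometric Universe, Oxford Univ. Press (1998), 31-47.

[Dou74]\, A. Douady --- {\it Le probl\`eme des modules locaux pour les espaces $\C$-analytiques compacts} --- Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 7} (1974), 569-602.

[EV88]\, H. Esnault, E. Viehweg --- {\it Deligne-Beilinson Cohomology} --- in Beilinson's Conjectures on Special Values of $L$-Functions, Academic Press (1988), 43-91.

[FFR21]\, S. Felten, M. Filip, H. Ruddat --- {\it Smoothing Toroidal Crossing Spaces} --- Forum Math. Pi {\bf 9} (2021), e7.

[Fri86]\, R. Friedman --- {\it Simultaneous Resolution of Threefold Double Points} --- Math. Ann. {\bf 274} (1986), 671-689.

[Fri91]\, R. Friedman --- {\it On Threefolds with Trivial Canonical Bundle} --- Proc. Sympos. Pure Math. {\bf 53} (1991), 103-134.

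[Fri19]\, R. Friedman --- {\it The $\partial\bar\partial$-Lemma for General Clemens Manifolds} --- Pure Appl. Math. Q. {\bf 15} (2019), 1001-1028.

[FLY12]\, J. Fu, J. Li, S.-T. Yau --- {\it Balanced Metrics on Non-K\"ahler Calabi-Yau Threefolds} --- J. Diff. Geom. {\bf 90} (2012), 81-129.

[Gra74]\, H. Grauert --- {\it Der Satz von Kuranishi f\"ur kompakte komplexe R\"aume} --- Invent. Math. {\bf 25} (1974), 107-142.

[Hai95]\, R. Hain --- {\it Torelli Groups and Geometry of Moduli Spaces of Curves} --- in Current Topics in Complex Algebraic Geometry, MSRI Publ. {\bf 28} (1995), 97-143.

[HS23]\, K. Hashimoto, T. Sano --- {\it Examples of Non-K\"ahler Calabi-Yau $3$-Folds with Arbitrarily Large $b_2$} --- Geom. Topol. {\bf 27} (2023), 131-152.

[Huy16]\, D. Huybrechts --- {\it Lectures on K3 Surfaces} --- Cambridge Univ. Press, 2016.

[KN94]\, Y. Kawamata, Y. Namikawa --- {\it Logarithmic Deformations of Normal Crossing Varieties and Smoothing of Degenerate Calabi-Yau Varieties} --- Invent. Math. {\bf 118} (1994), 395-409.

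[Kre79]\, M. Kreck --- {\it Isotopy Classes of Diffeomorphisms of $(k-1)$-Connected Almost-Parallelizable $2k$-Manifolds} --- Lecture Notes in Math. {\bf 763}, Springer (1979), 643-663.

[Li22]\, C. Li --- {\it Polarized Hodge Structures for Clemens Manifolds} --- arXiv:2202.10353.

[LT96]\, P. Lu, G. Tian --- {\it The Complex Structures on Connected Sums of $S^3\times S^3$} --- in Manifolds and Geometry (Pisa, 1993), Cambridge Univ. Press (1996), 284-293.

[Nik80]\, V. V. Nikulin --- {\it Integral Symmetric Bilinear Forms and Some of Their Applications} --- Math. USSR Izv. {\bf 14} (1980), 103-167.

[Pal76]\, V. P. Palamodov --- {\it Deformations of Complex Spaces} --- Russian Math. Surveys {\bf 31} (1976), no. 3, 129-197.

[Pop19]\, D. Popovici --- {\it Holomorphic Deformations of Balanced Calabi-Yau $\partial\bar\partial$-Manifolds} --- Ann. Inst. Fourier {\bf 69} (2019), 673-728.

[Rei87]\, M. Reid --- {\it The Moduli Space of $3$-Folds with $K=0$ May Nevertheless Be Irreducible} --- Math. Ann. {\bf 278} (1987), 329-334.

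[Ros06]\, M. Rossi --- {\it Geometric Transitions} --- J. Geom. Phys. {\bf 56} (2006), 1940-1983.

[SD74]\, B. Saint-Donat --- {\it Projective Models of K-3 Surfaces} --- Amer. J. Math. {\bf 96} (1974), 602-639.

[Wal66]\, C. T. C. Wall --- {\it Classification Problems in Differential Topology V. On Certain $6$-Manifolds} --- Invent. Math. {\bf 1} (1966), 355-374.

}

\end{document}
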